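\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\CC}{\mathcal C}
\newcommand{\CD}{\mathcal D}
\newcommand{\CF}{\mathcal F}
\newcommand{\CL}{\mathcal L}
\newcommand{\sT}{\mathsf T}
\newcommand{\su}{\mathsf u}
\newcommand{\tO}{\widetilde O}

\title{A Wong--Zakai theorem with optimal rate\\ for stochastic PDEs with $\CC^2$ diffusion coefficient}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the renormalised smooth approximations to the nonlinear stochastic heat equation with space-time white noise converge to the It\^o solution at rate $\eps^{1/2}$, and that this rate is optimal. The diffusion coefficient needs only two derivatives and the drift only has to be Lipschitz. For bounded coefficients the estimate holds in every $L^p$, on the circle and on the whole line.
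\end{abstract}

\tableofcontents

\section{Introduction}

When the Brownian motion in the equation $dx=h(x)\,dt+g(x)\,dB$ is smoothed and the drift $\frac12g'g$ is subtracted, the solutions of the resulting ODEs approach the It\^o solution. This is the theorem of Wong and Zakai \cite{WZ}, and two bounded derivatives of $g$ are enough for it \cite[Ch.~VI]{IW}. We study the same question for
\begin{equation}\label{e:SPDE}
\partial_tu=\partial_x^2u+H(u)+G(u)\,\xi\;,\qquad u(0,\cdot)=u_0\;,
\end{equation}
where $\xi$ is space-time white noise, the product is understood in the It\^o sense \cite{Walsh}, and the spatial domain $\CD$ is either the circle $S^1$ or the line $\R$.

Let $\rho\colon\R^2\to\R$ be smooth, compactly supported, even in $x$, and of integral one. Put $\rho_\eps(t,x)=\eps^{-3}\rho(\eps^{-2}t,\eps^{-1}x)$ and $\xi_\eps=\rho_\eps*\xi$. Hairer and Pardoux \cite{HP} discovered that the right approximation to \eqref{e:SPDE} is
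\begin{equation}\label{e:approx}
\partial_tu_\eps=\partial_x^2u_\eps+\bigl(H-\eps^{-1}c\,G'G-c^{(1)}G'^3G-c^{(2)}G''G'G^2\bigr)(u_\eps)+G(u_\eps)\,\xi_\eps\;,
\end{equation}
with $u_\eps(0,\cdot)=u_0$ and with constants $c,c^{(1)},c^{(2)}$ that depend on $\rho$ and are recalled in Section~\ref{s:const}. Using regularity structures \cite{Hai}, they proved that $u_\eps\to u$ in probability when $\CD=S^1$, $H\in\CC^2$ and $G\in\CC^5$, with $H'$ and $G'$ bounded. Their argument gives a rate $\eps^\beta$ with $\beta<1/20$.

Chandra and Shen \cite{CS} extended this theorem to non-Gaussian noises. Esquivel and Weber \cite{EW} used the same framework to construct a stochastic flow when the drift is cubic and $G\in\CC^5_b$. More is known in the linear case $G(u)=u$. Hairer and Labb\'e \cite{HL} treated it on the whole line, and Gu and Tsai \cite{GT} obtained convergence in $L^p$ from the Feynman--Kac formula. For the KPZ equation, which is the logarithm of the linear case, Gerencs\'er, Hsu and Steele \cite{GHS} recently showed that the sharp rate is $1/2$ and identified the fluctuations of the error. For nonlinear $G$, we know of no result that gives the sharp rate, works on the line, or comes close to the two derivatives that appear in \eqref{e:approx}. The purpose of this article is to do all three.

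If $G$ is only $\CC^2$, the drift in \eqref{e:approx} is only continuous and uniqueness is not guaranteed. By a \emph{solution} we mean any measurable choice of pathwise mild solutions. We call it \emph{non-anticipative} if $u_\eps(t,\cdot)$ is a function of $\xi_\eps$ up to time $t$. For bounded coefficients there are a smallest and a largest solution, both non-anticipative, and they coincide if $G''$ is Lipschitz (Lemma~\ref{l:extremal}). We write $P$ for the heat kernel, $\|\cdot\|_p$ for the norm of $L^p(\Omega)$, and $\CC^\alpha$ for the H\"older spaces associated with the parabolic distance $|(t,x)|=|t|^{1/2}+|x|$.

\begin{theorem}\label{t:main}
Let $\CD=S^1$ or $\CD=\R$. Let $G\in\CC^2$ with $G,G',G''$ bounded, let $H$ be bounded and Lipschitz, and let $u_0$ be bounded and measurable. For every $T>0$ and $p<\infty$ there is a constant $C$ such that every solution of \eqref{e:approx} satisfies
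\begin{equation}\label{e:rate}
\sup_{z\in[0,T]\times\CD}\|u_\eps(z)-u(z)\|_p\le C\eps^{1/2}\;,\qquad\eps\in(0,1]\;.
\end{equation}
If $\alpha,\beta\ge0$ satisfy $\alpha+\beta<\frac12$ and $\mathfrak K\subset[0,T]\times\CD$ is compact, then also
\begin{equation}\label{e:holderrate}
\bigl\|\,\|u_\eps-u\|_{\CC^\alpha(\mathfrak K)}\bigr\|_p\le C_{\alpha,\beta,\mathfrak K}\,\eps^\beta\;.
\end{equation}
The rate in \eqref{e:rate} is optimal: for non-anticipative solutions and every $z=(t,x)$ with $t>0$,
\begin{equation}\label{e:lower}
\liminf_{\eps\to0}\eps^{-1}\,\E|u_\eps(z)-u(z)|^2\ge\|P*\rho-P\|^2_{L^2(\R^2)}\;\E\,G(u(z))^2\;.
\end{equation}
\end{theorem}

The norm in \eqref{e:lower} is strictly positive, because $P*\rho$ is bounded and $P$ is not. On the circle, the boundedness assumptions can be removed by localisation. The following statement contains \cite[Thm~1.1]{HP}.

\begin{corollary}\label{c:circle}
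Let $\CD=S^1$, $G\in\CC^2$, $H$ locally Lipschitz and $u_0$ bounded. Assume that $u$ almost surely does not explode on $[0,T]$, which is the case if $G$ and $H$ grow at most linearly. Let $u_\eps$ be any solution of \eqref{e:approx}, continued up to its explosion time. Then $u_\eps$ exists on $[0,T]$ with probability tending to one,
\[
\eps^{-\beta}\|u_\eps-u\|_{\CC^\alpha([0,T]\times S^1)}\to0\quad\text{in probability}
\]
for all $\alpha,\beta\ge0$ with $\alpha+\beta<\frac12$, and
\[
\lim_{M\to\infty}\limsup_{\eps\to0}\sup_{z\in[0,T]\times S^1}\PP\bigl(|u_\eps(z)-u(z)|>M\eps^{1/2}\bigr)=0\;.
\]
\end{corollary}

\begin{remark}
Two derivatives are what it takes to write down \eqref{e:approx}. No modulus of continuity of $G''$ enters the rate: $C$ depends on $G$ only through the supremum norms of $G$, $G'$ and $G''$. In \cite[Rem.~1.5]{HP}, three derivatives were regarded as the least one could ask for. We get by with two because we never use a stability estimate for \eqref{e:approx} on macroscopic times. We show that $u_\eps$ solves the It\^o equation up to an error $\eps^{1/2}$, and the stability of that equation only requires Lipschitz coefficients.
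\end{remark}

\begin{remark}
On the line we need bounded coefficients, so the linear results of \cite{HL,GT} are not contained in ours. We do not identify the limit of the rescaled error, as \cite{GHS} does for KPZ, and we do not obtain the pathwise solution map of \cite{HP}. The proof uses that the noise is Gaussian and that the equation is scalar.
\end{remark}

\begin{remark}
Several of our tools are borrowed. Splitting a time integral into conditional means and martingale differences is the mechanism of L\^e's stochastic sewing lemma \cite{Le}. Comparing a solution with a Gaussian variable obtained by freezing the diffusion coefficient is the method used for densities in \cite{FP,DR}. The Clark--Ocone formula is applied in \cite{GT} to the Brownian path of the Feynman--Kac formula, whereas we apply it to the noise. Dareiotis and Gerencs\'er \cite{DG} also use It\^o calculus in place of regularity structures, for a different singular limit of \eqref{e:SPDE} in which the noise is white in time.
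\end{remark}

Section~\ref{s:main} reduces the results above to three estimates on $u_\eps$. The first two are proved in Section~\ref{s:local}, where an expansion over times of order $\eps^2$ also produces $c$, $c^{(1)}$ and one part of $c^{(2)}$. The other part of $c^{(2)}$ comes from an average over all longer time scales. It is computed in Section~\ref{s:drift}, which also deals with the roughness of $G''$.

\section{Values of the constants}\label{s:const}

Replacing $(\rho,\eps)$ by $(\rho_a,\eps/a)$ changes neither $\xi_\eps$ nor, by the formulae below, the equation \eqref{e:approx}. We therefore assume that $\rho$ is supported in $[-\frac12,\frac12]^2$. With $z_*=(\frac12,0)$, the shifted mollifier $\phi=\rho(\cdot-z_*)$ is supported at times in $[0,1]$. We set $P(t,x)=0$ for $t\le0$ and define
\[
R(z)=\int\rho(z+w)\rho(w)\,dw\;,\qquad Q=PR\;,\qquad c=\int Q\;,\qquad A=Q-c\,\delta_0\;,
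\]
\[
K=P*R\;,\qquad k=A*P\;,\qquad P_\phi=P*\phi\;,\qquad k_\phi=k*\phi\;.
\]
The covariance $R$ is even, is supported in $[-1,1]^2$, and is unchanged if $\rho$ is replaced by $\phi$. Note that $K(0)=c$. The remaining constants are
\begin{equation}\label{e:constants}
\begin{aligned}
c^{(1)}&=\iint P(y_1)P(y_2)R(y_1+y_2)K(-y_2)\,dy_1dy_2+\int(P*A*P)\,R\;,\\
c^{(2,1)}&=\iint P(y_1)P(y_2)R(y_1+y_2)K(y_1)\,dy_1dy_2\;,\\
c^{(2,2)}&=\int P_\phi\,k_\phi=\iint k(y_1)P(y_2)R(y_1-y_2)\,dy_1dy_2\;,
\end{aligned}
\end{equation}
and $c^{(2)}=c^{(2,1)}+c^{(2,2)}$. They are the constants of \cite[Sec.~2]{HP}, whose kernel $\rho^{(2)}$ is to be read as the covariance $R$.

We record some kernel bounds. Let $\bar P(t,x)=P(2t,x)$. Then
\begin{equation}\label{e:kbounds}
|k|\lesssim(1+t)^{-1}\bar P\;,\qquad|A*k|\lesssim(1+t)^{-2}\bar P\;,\qquad\int A*k=0\;.
\end{equation}
For bounded $t$, the two inequalities follow from $|Q|\lesssim P$ and $P*P=tP$. For large $t$ they follow from Taylor's formula, since $A$ has compact support and annihilates $1$ and $x$. The identity holds because $\int A=0$ and $\int k(t,x)\,dx=0$ for $t>1$. Next, put
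\[
\Pi_0(t,x)=\one_{0\le t\le2}\,e^{-2|x|}\;,\qquad\Pi(t,x)=\one_{t\ge0}\,(1+t)^{-1/2}e^{-|x|/\sqrt{1+t}}\;.
\]
By \eqref{e:kbounds}, for $a\in\{0,1\}$,
\begin{equation}\label{e:Pi}
|P_\phi|+P*\Pi_0\lesssim\Pi\;,\quad|k_\phi|+|k|*\Pi_0\lesssim\frac{\Pi}{1+t}\;,\quad\int\Pi(t,x)^2(1+|x|)^a\,dx\lesssim(1+t)^{\frac{a-1}2}\;.
\end{equation}
In particular the integral defining $c^{(2,2)}$ converges absolutely, and
\begin{equation}\label{e:c22}
\int_0^\tau\!\!\int P_\phi\,k_\phi\,dx\,dt=c^{(2,2)}+O(\tau^{-1/2})\;,\qquad\tau\ge1\;.
\end{equation}
The other integrals in \eqref{e:constants} involve only bounded times and converge as well.

\section{Microscopic variables}\label{s:micro}

\subsection{The rescaled equation}

It suffices to consider small $\eps$. Set
\[
\lambda=\eps^{1/2}\;,\qquad\sT=T\lambda^{-4}\;,\qquad\Lambda=\lambda^{-2}\CD\;,\qquad\CL=\partial_t-\partial_x^2\;.
\]
On $[0,\sT]\times\Lambda$, consider $U(t,x)=u_\eps(\eps^2t,\eps x)$ and $\su(t,x)=u(\eps^2t,\eps x)$, with common initial condition $U_0$. Let $W(t,x)=\eps^{3/2}\xi(\eps^2(t+\frac12),\eps x)$, which is a white noise on $\R\times\Lambda$. Denote its filtration by $\CF_t$ and write $\E_t=\E(\,\cdot\,|\CF_t)$. The field $\eta=\phi*W$ has covariance $R$, and $\eta(t,\cdot)$ depends only on $W$ at times in $[t-1,t]$. Equation \eqref{e:approx} becomes
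\begin{equation}\label{e:micro}
\CL U=F(U)+\lambda^4B(U)\;,\qquad F(U)=\lambda G(U)\eta-\lambda^2c\,G'G(U)\;,
\end{equation}
where
\begin{equation}\label{e:B}
B=H-c^{(1)}G'^3G-c^{(2)}f+b\;,\qquad f=G''G'G^2\;,
\end{equation}
and $b=0$ on the line.

On the circle, all kernels are periodised and $|x|$ is the distance to the origin in $\Lambda$. We then define $Q,c,A,K,k,c^{(1)}$ and $c^{(2,1)}$ with the periodised heat kernel. This changes $Q$ by $O(\lambda^n)P$ and the three constants by $O(\lambda^n)$, for every $n$. We put the discrepancy into $b$, which is continuous and satisfies $\sup|b|\lesssim\lambda$. The periodised bounds \eqref{e:kbounds} remain true, and so do \eqref{e:Pi} and \eqref{e:c22} up to time $\sT$. For \eqref{e:c22}, note that the cross terms between different periods are bounded by
\[
\sum_{n\ne0}\int_0^\sT(1+t)^{-3/2}\exp\Bigl(-\frac{n^2\lambda^{-4}}{C(1+t)}\Bigr)dt\lesssim\lambda^2\lesssim\tau^{-1/2}\;.
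\]
From now on the two domains are treated together.

\begin{lemma}\label{l:extremal}
Under the assumptions of Theorem~\ref{t:main}, there are non-anticipative solutions $U^-\le U^+$ of \eqref{e:micro} such that every solution on any interval $[0,t]$ lies between them. They coincide if $B$ is Lipschitz.
\end{lemma}

\begin{proof}
Almost surely $|\eta|\lesssim1+|x|$ on $[0,\sT]\times\Lambda$, so solutions grow at most linearly in $x$. Linear equations whose potential has this growth are uniquely solved by the Feynman--Kac formula. For Lipschitz $B$, this gives convergence of the Picard iteration, uniqueness, and the comparison principle.

In general, the bounded Lipschitz functions $B_n(a)=\sup_{a'}(B(a')-n|a-a'|)$ decrease to $B$ locally uniformly. The corresponding solutions are non-anticipative, decrease in $n$, and dominate every solution of \eqref{e:micro}. By dominated convergence their limit $U^+$ solves \eqref{e:micro}. The construction of $U^-$ is symmetric.
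\end{proof}

\subsection{Notation for error terms}

We always write $z=(t,x)$, $z'=(t',x')$ and $w=(r,y)$. For a kernel $\kappa$ we set $\kappa*_rX=\kappa*(\one_{t>r}X)$, and $P_t$ is the heat semigroup. The size of the small-scale increments of $U$ will be
\[
\mu=\mu(t)=(1+t)^{-1/4}\;,\qquad\text{and we note that }\lambda\lesssim\mu\text{ on }[0,\sT]\;.
\]
We write $X=O(a)$ if $\|X\|_p\le C_p\,a$ for every $p<\infty$, uniformly in $\eps$ and in all space-time variables and scales. We write $X=\tO_\tau(a)$ if in addition $X(z)$ is $\CF_t$-measurable and $\E_{t-\tau}X(z)=0$.

\begin{lemma}\label{l:blocks}
If $X(z)=\tO_\tau(a(t))$ and $\kappa$ is deterministic, then
\[
\int\kappa X=O\Bigl(\tau^{1/2}\Bigl(\int\|\kappa(t,\cdot)\|_{L^1}^2\,a(t)^2\,dt\Bigr)^{1/2}\Bigr)\;.
\]
\end{lemma}

\begin{proof}
Let $X_n$ be the part of the integral with $t\in(n\tau,(n+1)\tau]$. Both $(X_{2n})$ and $(X_{2n+1})$ are sequences of martingale differences. For $p\ge2$, the inequalities of Burkholder and Minkowski give $\|\sum X_n\|_p^2\lesssim\sum\|X_n\|_p^2$. It remains to apply Cauchy--Schwarz in time to each $\|X_n\|_p$.
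\end{proof}

We write $X\simeq Y$ if $P*_3(X-Y)=O(\lambda)$ on $[0,\sT]\times\Lambda$. Since $\int_0^\sT\mu^3\lesssim\lambda^{-1}$ and $\int_0^\sT\mu^2\lesssim\lambda^{-2}$, we have
\begin{equation}\label{e:negl}
O(\lambda^2\mu^3)\simeq0\;,\qquad P*_3\tO_\tau(\lambda^2\mu)=O(\lambda\tau^{1/2})\;.
\end{equation}
In particular $O(\lambda^4\mu)\simeq0$.

Two standard facts will be used repeatedly. Stochastic integrals are bounded by $\|\int m\,dW\|_p^2\lesssim\int\|m(w)\|_p^2\,dw$ for $p\ge2$. Also, if $0\le a<1$ and a bounded function $g\ge0$ satisfies
\begin{equation}\label{e:gronwall}
g(t)\lesssim t^{-a}+\lambda^2\int_0^t(t-r)^{-1/2}g(r)\,dr\quad\text{on }(0,\sT]\;,
\end{equation}
then $g(t)\lesssim t^{-a}$. This follows by iteration, because $\lambda^2\sT^{1/2}=T^{1/2}$.

\section{Main estimates and proof of the results}\label{s:main}

Everything follows from the next theorem, which is proved in Sections~\ref{s:local} and~\ref{s:drift}.

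\begin{theorem}\label{t:est}
Under the assumptions of Theorem~\ref{t:main}, let $U$ be an adapted solution of \eqref{e:micro}. The following estimates hold on $[0,\sT]\times\Lambda$.
\begin{itemize}
\item[(a)] One has $U(z)=O(1)$ and, for $t'\le t$,
\[
U(z)-U(z')=O\bigl(\mu(t)(1+|z-z'|)^{1/2}\bigr)\;.
\]
\item[(b)] For $t\ge6$ and $2\le\tau\le t/2$,
\[
U(z)=\E_{t-\tau}U(z)+\lambda G(U(t-\tau,x))\int_{t-\tau}^t\!\int_\Lambda P_\phi(z-w)\,W(dw)+O\bigl(\lambda\mu(t)\tau^{1/2}\bigr)\;.
\]
\item[(c)] One has
\[
U(z)=P_tU_0(x)+\lambda^4\bigl(P*_0H(U)\bigr)(z)+\lambda\int_0^t\!\int_\Lambda P_\phi(z-w)G(U(w))\,W(dw)+O(\lambda)\;.
\]
\end{itemize}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{t:main}]
\emph{The pointwise bound.} By Lemma~\ref{l:extremal} we may assume that $U$ is adapted. In terms of the shifted noise $W$, the It\^o solution satisfies
\begin{equation}\label{e:ito}
\su(z)=P_tU_0(x)+\lambda^4\bigl(P*_0H(\su)\bigr)(z)+\lambda\int_{-1/2}^{t-1/2}\!\int_\Lambda P(z-z_*-w)G(\su(w+z_*))\,W(dw)\;.
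\end{equation}
The times $r<0$ contribute $O(\lambda)$. The kernel $P_\phi-P(\cdot-z_*)$ is a translate of $P*\rho-P$, which is bounded by a multiple of $t^{-1}\bar P$ for $t\ge1$ and has $L^2$ norm of order one. We may thus replace $P_\phi(z-w)$ by $P(z-z_*-w)$ in (c) at the cost of $O(\lambda)$.

Fix $p\ge2$ and let $d(t)=\sup_x\|U(z)-\su(z)\|_p$. By (a),
\[
\|G(U(w))-G(\su(w+z_*))\|_p\lesssim\mu(r)+d(r+\tfrac12)\;.
\]
Subtracting \eqref{e:ito} from (c) therefore gives
\[
d(t)^2\lesssim\lambda^2+\Bigl(\lambda^4\int_0^td(r)\,dr\Bigr)^2+\lambda^2\int_0^t\frac{\mu(r)^2+d(r)^2}{(t-r)^{1/2}}\,dr\lesssim\lambda^2+\lambda^2\int_0^t\frac{d(r)^2}{(t-r)^{1/2}}\,dr\;.
\]
By \eqref{e:gronwall}, $d\lesssim\lambda$, which is \eqref{e:rate}.

\emph{The H\"older bound.} Let $U$ now be any solution. Since $G$ and $H$ are bounded, the increments of $\su-P_tU_0$ are $O(\lambda|z-z'|^{1/2})$. By \eqref{e:rate}, the field $Z=U-P_tU_0$ then has spatial increments $O(\lambda(1+|x-x'|))$. Moreover $\CL Z=O(\lambda)$ and $Z(0,\cdot)=0$. For $|z-z'|\le1$ and $t'\le t$, Duhamel's formula from time $(t'-1)\vee0$ thus shows that $Z(z)-Z(z')=O(\lambda|z-z'|)$. For $|z-z'|\ge1$ we use \eqref{e:rate}. In the original variables, we have obtained
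\[
\|(u_\eps-u)(z)-(u_\eps-u)(z')\|_p\lesssim(\eps\wedge|z-z'|)^{1/2}\le\eps^\beta|z-z'|^{\frac12-\beta}\;.
\]
Kolmogorov's criterion with $p$ large gives \eqref{e:holderrate}.

\emph{The lower bound.} Let $z$ be the microscopic point corresponding to the point in \eqref{e:lower}, so that $\mu(t)\asymp\lambda$. Fix $\tau\ge2$ and put $g=G(U(t-\tau,x))$. By (a) and \eqref{e:rate}, we can replace $G(\su(w+z_*))$ by $g$ in the part of \eqref{e:ito} with $r>t-\tau$, at the cost of $O(\lambda^2\tau^{1/2})$. Together with (b), this gives
\[
(1-\E_{t-\tau})(U-\su)(z)=\lambda g\int_{t-\tau}^t\!\int_\Lambda(P*\rho-P)(z-z_*-w)\,W(dw)+O(\lambda^2\tau^{1/2})\;.
\]
The integral is independent of $g$, and $g=G(\su(z))+O(\lambda\tau^{1/4})$. Since $1-\E_{t-\tau}$ is a contraction on $L^2(\Omega)$, we obtain \eqref{e:lower} by letting first $\eps\to0$ and then $\tau\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:circle}]
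Given $\delta>0$, choose $L>\|u_0\|_\infty+1$ so that the event $\Omega_L=\{\sup|u|\le L-1\}$ has probability at least $1-\delta$. Choose coefficients as in Theorem~\ref{t:main} that agree with $G$ and $H$ on $[-L,L]$. On $\Omega_L$, the truncated It\^o solution equals $u$. By \eqref{e:holderrate}, both extremal solutions of the truncated equation \eqref{e:approx} stay within $\frac12$ of $u$ on an event $\Omega'\subset\Omega_L$, whose probability is at least $1-2\delta$ for small $\eps$.

On $\Omega'$, the solution $u_\eps$ lies between them until it leaves $[-L,L]$, so it never does. The field equal to $u_\eps$ on $\Omega'$ and to the largest truncated solution elsewhere is a solution of the truncated equation. Applying Theorem~\ref{t:main} to it, with a slightly larger $\beta$, proves the claims.
\end{proof}

\section{Local expansion and a priori bounds}\label{s:local}

From now on $U$ is an adapted solution of \eqref{e:micro}. Note that $\CL U=O(\lambda)$.

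\subsection{The local solution}

Since $B$ is only continuous, we cannot differentiate $U$ with respect to the noise. We therefore drop $B$ for a short time. Fix $t\ge3$, set $s=t-2$, and let $v=v^t$ solve
\[
\CL v=F(v)\quad\text{on }(s,t]\times\Lambda\;,\qquad v(s,\cdot)=U(s,\cdot)\;.
\]
Consider on this strip a linear operator $\CL-\Theta$ with $|\Theta|\lesssim\lambda(1+|\eta|)$. By the Feynman--Kac formula, its fundamental solution $J(z',w)$ is bounded by $P(z'-w)$ times an average of $\exp(C\int(1+|\eta|))$ over Brownian bridges. For each fixed path, this exponential is $O(1)$ by Jensen's inequality in time. Hence
\begin{equation}\label{e:J}
J(z',w)=O\bigl(P(z'-w)\bigr)\;.
\end{equation}
The difference $U-v$ solves such an equation, with source $\lambda^4B(U)$ and with $\Theta$ a difference quotient of $F$. So, on the strip,
\begin{equation}\label{e:Uv}
U-v=O(\lambda^4)\;,\qquad F(U)-F(v)=O(\lambda^5)\;,\qquad\partial_x(U-v)=O(\lambda^4)\;,
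\end{equation}
where the last bound follows from the second one by Duhamel's formula.

Let $D$ be the Malliavin derivative with respect to $W$ restricted to the strip. The functions $G$ and $G'G$ are $\CC^1$ with bounded derivatives. Differentiating the Picard iteration and using \eqref{e:J} shows that $v$ is Malliavin differentiable in every $L^p$ and that, for $h\in L^2$ supported in the strip,
\begin{equation}\label{e:Dv}
\CL D_hv=\Theta\,D_hv+\lambda G(v)\,(\phi*h)\;,\qquad\Theta=\lambda G'(v)\eta-\lambda^2c\,(G'G)'(v)\;,
\end{equation}
with $D_hv(s,\cdot)=0$. We will use integration by parts and the Clark--Ocone formula \cite[Lem.~1.2.1, Prop.~1.3.14]{Nualart}, conditionally on $\CF_s$. For a differentiable $\CF_t$-measurable $X$, they state that
\begin{equation}\label{e:malliavin}
\E_s[X\,W(h)]=\E_s[D_hX]\;,\qquad X=\E_sX+\int_s^t\!\int_\Lambda\E_r[D_wX]\,W(dw)\;.
\end{equation}

For $t\ge3$, define
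\[
\Phi(z)=F(v^t)(z)\;,\qquad N(z)=\Phi(z)-\E_{t-2}\Phi(z)\;.
\]
By \eqref{e:Uv},
\begin{equation}\label{e:split}
\CL U=N+\E_s\Phi+\lambda^4B(U)+O(\lambda^5)\;.
\end{equation}

\subsection{First estimates}

We start with $N$. One has $D_w\Phi(z)=\lambda G(v(z))\phi(z-w)+\Theta(z)D_wv(z)$, and $D_wv(z)=O(\lambda\Pi_0(z-w))$ by \eqref{e:J} and \eqref{e:Dv}. Hence $N(z)=\int m(z,w)\,W(dw)$, where $m$ vanishes unless $r\in[s,t]$ and
\begin{equation}\label{e:m}
m(z,w)=\lambda\phi(z-w)\,\E_rG(v(z))+O\bigl(\lambda^2\Pi_0(z-w)\bigr)\;.
\end{equation}
The stochastic Fubini theorem and Young's inequality then give, for deterministic $\kappa\in L^1\cap L^2$,
\begin{equation}\label{e:N}
\int_{t>3}\kappa N=O\bigl(\lambda\|\kappa\|_{L^2}\bigr)\;.
\end{equation}

We turn to $\E_s\Phi$, and abbreviate $G_w=G(v(w))$, and similarly for other functions of $v$. Let $Y=D_hv$ with $h=\phi(z-\cdot)$, so that $W(h)=\eta(z)$ and $\phi*h=R(\cdot-z)$. Integration by parts gives
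\[
\E_s\Phi(z)=\lambda\,\E_s\bigl[G'_z\,(Y(z)-\lambda cG_z)\bigr]\;.
\]
With $Y_0=P*(G(v)R(\cdot-z))$, iterating \eqref{e:Dv} yields
\[
Y=\lambda Y_0+\lambda P*(\Theta Y_0)+\lambda P*\bigl(\Theta\,P*(\Theta Y_0)\bigr)+O(\lambda^4)\;.
\]
Since $Y_0(z)-cG_z=(A*G(v))(z)$, it follows from this and \eqref{e:Uv} that
\begin{equation}\label{e:expand}
\E_s\Phi(z)=\E_s\bigl[S(z)+S_1+S_2+S_3\bigr]+O(\lambda^5)\;,\qquad S=\lambda^2G'(U)\,\bigl(A*G(U)\bigr)\;.
\end{equation}
Here, with $\omega=P(z-w_1)P(w_1-w_2)R(z-w_2)\,dw_1dw_2$,
\begin{align*}
S_1&=\lambda^3G'_z\int G'_{w_1}G_{w_2}\,\eta(w_1)\,\omega\;,\qquad\quad S_2=-c\lambda^4G'_z\int(G'^2+GG'')_{w_1}G_{w_2}\,\omega\;,\\
S_3&=\lambda^4G'_z\int G'_{w_1}G'_{w_2}G_{w_3}\,\eta(w_1)\eta(w_2)\,P(z-w_1)P(w_1-w_2)P(w_2-w_3)R(z-w_3)\,dw_1dw_2dw_3\;.
\end{align*}
The measures in these integrals are finite, are supported at times in $[t-1,t]$, and have Gaussian tails around $x$.

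\begin{lemma}\label{l:grad}
For $t\ge1$ one has $\partial_xU(z)=O(\mu)$. For $t\ge3$ and $z'$ in the strip,
\begin{equation}\label{e:osc}
U(z')-U(s,x)=O\bigl(\mu(1+|x'-x|)\bigr)\;,
\end{equation}
and the same holds with $v(z')$ in place of $U(z')$. Moreover $\partial_x^2v(z)=O(\mu)$.
\end{lemma}

\begin{proof}
Fix $p\ge2$ and let $\nu(t)=\sup_x\|\partial_xU(z)\|_p$. Since $\CL U=O(\lambda)$, we have $\nu(t)\lesssim t^{-1/2}+\lambda t^{1/2}$, which settles $t\le4$. Duhamel's formula from time $s$ gives
\begin{equation}\label{e:osc0}
\|U(z')-U(s,x)\|_p\lesssim(\nu(s)+\lambda)(1+|x'-x|)\;.
\end{equation}
As $\int A=0$, it follows from \eqref{e:expand} that $\|\E_s\Phi(z)\|_p\lesssim\lambda^2\nu(s)+\lambda^3$.

For $t\ge4$, differentiate Duhamel's formula on $[0,t]$. The initial condition contributes $O(t^{-1/2})$, and the times in $[0,3]\cup[t-1,t]$ contribute $O(\lambda)$. On $[3,t-1]$ we insert \eqref{e:split}. The term $N$ gives $O(\lambda)$ by \eqref{e:N}, since $\partial_xP$ is square integrable over times larger than one. Hence
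\[
\nu(t)\lesssim t^{-1/2}+\lambda+\int_3^{t-1}\frac{\lambda^2\nu(r-2)+\lambda^3}{(t-r)^{1/2}}\,dr\lesssim\mu(t)+\lambda^2\int_1^t\frac{\nu(r)}{(t-r)^{1/2}}\,dr\;.
\]
By \eqref{e:gronwall}, $\nu\lesssim\mu$. Now \eqref{e:osc} follows from \eqref{e:osc0}, and its version for $v$ from \eqref{e:Uv}.

Finally, $\partial_xv=O(\mu)$ on the strip by \eqref{e:Uv}, so $\partial_xF(v)=\Theta\,\partial_xv+\lambda G(v)\partial_x\eta=O(\lambda)$. Therefore $\partial_x^2v(z)=\partial_xP_2\partial_xU(s,x)+(\partial_xP*_s\partial_xF(v))(z)=O(\mu)$.
\end{proof}

We draw two consequences. First, let $g=G(U(s,x))$ and let $h\in L^2$ be bounded and supported in the strip. Then $D_hv=O(\lambda)$, so \eqref{e:Dv} and \eqref{e:osc} give
\begin{equation}\label{e:Dfrozen}
\begin{aligned}
D_hv(z')&=\lambda g\,(P_\phi*h)(z')+O\bigl(\lambda\mu(1+|x'-x|)\bigr)\;,\\
D_h\partial_xv(z)&=\lambda g\,(\partial_xP_\phi*h)(z)+O(\lambda\mu)\;.
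\end{aligned}
\end{equation}
Second, we may replace $\E_rG(v(z))$ by $G(U(w))$ in \eqref{e:m}, at the cost of $O(\lambda\mu\Pi_0(z-w))$. For $\kappa\in\{P,k\}$, write $(\kappa*_3N)(z)=\int m_\kappa(z,w)\,W(dw)$. The integrand vanishes for $r<1$, and by \eqref{e:Pi} we have, for $r\ge0$,
\begin{equation}\label{e:mkappa}
\begin{aligned}
m_P(z,w)&=\lambda P_\phi(z-w)G(U(w))+O\bigl(\lambda\mu(r)\,\Pi(z-w)\bigr)\;,\\
m_k(z,w)&=\lambda k_\phi(z-w)G(U(w))+O\bigl(\lambda\mu(r)\,(1+t-r)^{-1}\Pi(z-w)\bigr)\;.
\end{aligned}
\end{equation}
For $r\le3$ this only says that both sides are of the size of the error term.

\subsection{The conditional mean}

\begin{lemma}\label{l:mean}
For $t\ge3$,
\begin{equation}\label{e:star}
\CL U=N+S+\lambda^4\bigl[B(U)+c^{(1)}G'^3G(U)+c^{(2,1)}f(v^t)\bigr]+\tO_2(\lambda^2\mu)+O(\lambda^4\mu)\;.
\end{equation}
\end{lemma}

\begin{proof}
In $S_1$ we integrate by parts once more, in the direction $h=\phi(w_1-\cdot)$. Then $P_\phi*h=K(\cdot-w_1)$, so \eqref{e:Dfrozen} gives
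\[
\E_sS_1=\lambda^4\E_s\int g\bigl[G''_zG'_{w_1}G_{w_2}K(z-w_1)+c\,G'_zG''_{w_1}G_{w_2}+G'_zG'_{w_1}G'_{w_2}K(w_2-w_1)\bigr]\omega+O(\lambda^4\mu)\;.
\]
By Lemma~\ref{l:grad}, we can move the argument of any factor $G$ or $G'$ to any of the points $z$, $w_i$, $(s,x)$ at the cost of $O(\lambda^4\mu)$. The argument of $G''$ is never moved.

The first term in the bracket gives $c^{(2,1)}f(v(z))$. The second cancels the part of $S_2$ that contains $G''_{w_1}$. The third gives $G'^3G$ times the first integral in the definition of $c^{(1)}$. In $S_3$ we move all arguments to $(s,x)$. Since $\eta(w_1)\eta(w_2)$ is independent of $\CF_s$, it is then replaced by $R(w_1-w_2)$. Together with the rest of $S_2$, this gives $G'^3G$ times
\[
\int(P*Q*P-c\,P*P)\,R=\int(P*A*P)\,R\;.
\]
Thus $\E_s\Phi=\E_sX+O(\lambda^4\mu)$ with $X=S+\lambda^4c^{(1)}G'^3G(U)+\lambda^4c^{(2,1)}f(v^t)$. Since $X=O(\lambda^2\mu)$ by \eqref{e:osc}, we have $\E_sX=X+\tO_2(\lambda^2\mu)$. It remains to insert this into \eqref{e:split}.
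\end{proof}

\subsection{Proof of Theorem~\ref{t:est}(a) and (b)}

Let $\Gamma(a)=\int_0^aG'^2$ and $\gamma=\Gamma(U)\one_{t\ge0}$. Since $|G'(a)(G(a')-G(a))-\Gamma(a')+\Gamma(a)|\lesssim|a'-a|^2$, we have $S=\lambda^2A*\gamma+O(\lambda^2\mu^2)$. So \eqref{e:star} implies that, for $t\ge3$,
\begin{equation}\label{e:starstar}
\CL U=N+\lambda^2A*\gamma+\tO_2(\lambda^2\mu)+O(\lambda^2\mu^2)\;.
\end{equation}
The second term is small once it is integrated. Indeed, $\one_{t>r}A*\gamma-A*_r\gamma$ is supported at times in $[r,r+1]$, and $P*(A*_r\gamma)=k*_r\gamma$. With $n_p=\sup_z\|U(z)\|_p<\infty$, the bound \eqref{e:kbounds} therefore gives
\begin{equation}\label{e:total}
\bigl\|\bigl(P*_r(A*\gamma)\bigr)(z)\bigr\|_p\lesssim n_p\log(2+t-r)\;.
\end{equation}

Apply Duhamel's formula from time $3$ to \eqref{e:starstar}. By \eqref{e:N}, \eqref{e:total} and \eqref{e:negl},
\[
n_p\lesssim1+\lambda\sT^{1/4}+\lambda^2|\log\lambda|\,n_p+\lambda+\lambda^2\sT^{1/2}\;.
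\]
Hence $n_p\lesssim1$ for $\lambda\le\lambda_0(p)$. For larger $\lambda$ this follows from $\CL U=O(\lambda)$. In particular, $\lambda^2A*\gamma\simeq0$.

The bound on increments is now trivial if $t\le8$ or $|z-z'|^2\ge t/2$. Otherwise $t'\ge t/2\ge4$, and we use the same Duhamel formula. The datum at time $3$ contributes $O(|z-z'|t^{-1/2})$. The two middle terms of \eqref{e:starstar} contribute $O(\lambda)$ at each of the two points. The standard bounds
\[
\int_{r>0}|P(z-w)-P(z'-w)|^2\,dw\lesssim|z-z'|\;,\qquad\int_{r>0}|P(z-w)-P(z'-w)|\,\mu(r)^2\,dw\lesssim|z-z'|
\]
show that the first and last terms contribute $O(\lambda|z-z'|^{1/2})$ and $O(\lambda^2|z-z'|)$. Since $|z-z'|\le t^{1/2}$, this proves (a).

For (b), apply Duhamel's formula from time $t-\tau$. By \eqref{e:total} and Lemma~\ref{l:blocks}, the last three terms of \eqref{e:starstar} contribute
\[
O\bigl(\lambda^2\log(2+\tau)+\lambda^2\mu\tau^{1/2}+\lambda^2\mu^2\tau\bigr)=O(\lambda^2\tau^{1/2})\;.
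\]
Subtracting the conditional expectation, we obtain
\[
U(z)-\E_{t-\tau}U(z)=\int_{t-\tau}^t\!\int_\Lambda m_P(z,w)\,W(dw)+O(\lambda^2\tau^{1/2})\;.
\]
In this range of $r$, (a) gives
\begin{equation}\label{e:freeze}
G(U(w))=G(U(t-\tau,x))+O\bigl(\mu(t)(\tau^{1/2}+|x-y|)^{1/2}\bigr)\;.
\end{equation}
Inserting this into \eqref{e:mkappa} and using \eqref{e:Pi}, we find an error whose squared norm is at most of order $\lambda^2\mu^2\tau^{1/2}\int_0^\tau(1+r)^{-1/2}dr\lesssim\lambda^2\mu^2\tau$. This proves (b).\qed

\section{Identification of the drift}\label{s:drift}

We now show that the term $S$ in \eqref{e:star} averages to $\lambda^4c^{(2,2)}f(v^t)$, and that $f(v^t)$ can be replaced by $f(U)$. Neither step may use any regularity of $G''$. We set $\Psi=\frac12G'^2$, so that $\Psi'$ is bounded and $f=G^2\Psi'$.

\subsection{A local limit estimate}

Fix $z$ with $t\ge6$. Let $\tau_j=2^j$, and let $j_t$ be the largest $j$ with $\tau_j\le t/2$. For $1\le j\le j_t$, write $\E^j=\E_{t-\tau_j}$ and
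\[
a_j=\E^jU(z)\;,\quad g_j=G(U(t-\tau_j,x))\;,\quad\zeta_j=\int_{t-\tau_j}^t\!\int_\Lambda P_\phi(z-w)\,W(dw)\;,\quad X_j=a_j+\lambda g_j\zeta_j\;.
\]
Then $\E\zeta_j^2\asymp\tau_j^{1/2}$. For the lower bound, note that for $r\ge1$ the function $P_\phi(r,\cdot)$ has integral one and is bounded by a multiple of $\Pi$. Theorem~\ref{t:est} gives
\begin{equation}\label{e:Xj}
U(z)-X_j=O(\lambda\mu\tau_j^{1/2})\;,\qquad U(z)-a_j=O(\lambda\tau_j^{1/4})\;,\qquad g_{j+1}-g_j=O(\mu\tau_j^{1/4})\;,
\end{equation}
the last bound holding for $j<j_t$.

\begin{lemma}\label{l:llt}
For $1\le j\le j_t$, one has $\E^j[g_j^2\Psi'(X_j)]=\E^j f(v(z))+O(\mu\tau_j^{1/4})$.
\end{lemma}

\begin{proof}
Let first $j=1$, so that $\E^1=\E_s$ and $g_1=g$. Take $h=P_\phi(z-\cdot)$, restricted to the strip. Then $W(h)=\zeta_1$, and $D_hv(z)=\lambda g\|h\|^2_{L^2}+O(\lambda\mu)$ by \eqref{e:Dfrozen}. Also $v(z)-X_1=O(\lambda\mu)$. We integrate by parts, use that $\Psi$ is Lipschitz, and integrate back:
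\begin{align*}
\lambda g\|h\|_{L^2}^2\,\E_s\Psi'(v(z))&=\E_s[\Psi(v(z))\zeta_1]+O(\lambda\mu)=\E_s[\Psi(X_1)\zeta_1]+O(\lambda\mu)\\
&=\lambda g\|h\|_{L^2}^2\,\E_s\Psi'(X_1)+O(\lambda\mu)\;.
\end{align*}
Since $G(v(z))^2=g^2+O(\mu)$, the case $j=1$ follows.

Next, let $i<j_t$. Conditionally on $\CF_{t-\tau_i}$, both $X_i$ and $X_{i+1}$ are Gaussian. Their standard deviations are $\lambda|g_i|\|\zeta_i\|_2$ and $\lambda|g_{i+1}|\|\zeta_i\|_2$. Their means differ by $\E^i(X_i-X_{i+1})=O(\lambda\mu\tau_i^{1/2})$. The total variation distance between two Gaussian laws with means $m,m'$ and standard deviations $\varsigma>0$, $\varsigma'\ge0$ is at most $C(|m-m'|+|\varsigma-\varsigma'|)/\varsigma$. By \eqref{e:Xj}, this gives
\[
|g_i|\,\bigl|\E^i[\Psi'(X_i)-\Psi'(X_{i+1})]\bigr|=O(\mu\tau_i^{1/4})\;,
\]
which is trivially true on $\{g_i=0\}$ as well. As $G$ is bounded, it follows that
\[
\E^i\bigl[g_{i+1}^2\Psi'(X_{i+1})-g_i^2\Psi'(X_i)\bigr]=O(\mu\tau_i^{1/4})\;.
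\]
Apply $\E^j$ and sum over $i<j$ to conclude.
\end{proof}

\subsection{Averaging the term $S$}

\begin{lemma}\label{l:S}
One has $S\simeq\lambda^4c^{(2,2)}f(v^t)$.
\end{lemma}

\begin{proof}
For $t\le6$ both sides are $O(\lambda^2\mu^3)$, so we only consider $t\ge6$.

\emph{Step 1: reduction to a term linear in the increments of $U$.} Expanding the square shows that
\[
2G'(a)\bigl(G(a')-G(a)\bigr)=\Gamma(a')-\Gamma(a)+G'(a)^2(a'-a)-\int_a^{a'}\bigl(G'(q)-G'(a)\bigr)^2dq\;.
\]
The last integral is bounded by a multiple of $|a'-a|^3$, although $G$ has only two derivatives. Therefore
\begin{equation}\label{e:Slin}
S=\tfrac12\lambda^2A*\gamma+\lambda^2\Psi(U)\,(A*U)+O(\lambda^2\mu^3)\simeq\lambda^2\Psi(U)\,(A*U)\;.
\end{equation}

\emph{Step 2: decomposition of $A*U$ into scales.} Duhamel's formula from time $3$ and \eqref{e:kbounds} give $A*U=k*_3\CL U+O(t^{-1})$. We insert \eqref{e:starstar}. By \eqref{e:kbounds} and Lemma~\ref{l:blocks}, its last two terms contribute $O(\lambda^2\mu+\lambda^2\mu^2\log(2+t))=O(\mu^3)$. For the second term, we use $\int A*k=0$ to write
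\[
\bigl(k*_3(A*\gamma)\bigr)(z)=\int(A*k)(z-z')\bigl(\gamma(z')-\gamma(z)\bigr)\,dz'+O(t^{-1})\;.
\]
By Theorem~\ref{t:est}(a), $\gamma(z')-\gamma(z)=O(\mu(t)(1+|z-z'|)^{1/2})$ for all $t'\le t$, including negative $t'$. By \eqref{e:kbounds} the integral is thus $O(\mu)$, and this term also contributes $O(\mu^3)$.

It remains to consider $k*_3N=\int m_k\,dW$. Let $I_1=(0,2]$ and $I_j=(\tau_{j-1},\tau_j]$ for $j\ge2$, and set
\[
M_j=\int_{t-r\in I_j}m_k(z,w)\,W(dw)\;,\qquad\bar\zeta_j=\int_{t-r\in I_j}k_\phi(z-w)\,W(dw)\;.
\]
By \eqref{e:Pi} and \eqref{e:mkappa}, the times with $t-r>\tau_{j_t}$ contribute $O(\lambda t^{-3/4})$. Hence
\begin{equation}\label{e:AU}
(A*U)(z)=\sum_{j=1}^{j_t}M_j+O(\mu^3)\;.
\end{equation}
The same bounds, together with \eqref{e:freeze}, give
\begin{equation}\label{e:Mj}
\bar\zeta_j=O(\tau_j^{-3/4})\;,\qquad M_j=O(\lambda\tau_j^{-3/4})\;,\qquad M_j-\lambda g_j\bar\zeta_j=O(\lambda\mu\tau_j^{-1/2})\;.
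\end{equation}

\emph{Step 3: averaging at each scale.} We regard the terms with index $j$ as fields in $z$, equal to zero where $j>j_t$. By \eqref{e:Mj},
\[
\lambda^2\Psi(U)M_j=\lambda^2\E^j[\Psi(U)M_j]+\tO_{\tau_j}(\lambda^3\tau_j^{-3/4})\;.
\]
By \eqref{e:negl}, the convolution of the last term with $P$ is $O(\lambda\tau_j^{-1/4})$, which is summable in $j$.

Since $\E^jM_j=0$, we may subtract $\Psi(a_j)$ from $\Psi(U)$ in the conditional expectation. We then replace $M_j$ by $\lambda g_j\bar\zeta_j$, and after that $U(z)$ by $X_j$. By \eqref{e:Xj} and \eqref{e:Mj}, each replacement costs $O(\lambda^2\mu\tau_j^{-1/4})$. Let $\sigma_j=\E[\zeta_j\bar\zeta_j]$, so that $|\sigma_j|\lesssim\tau_j^{-1/2}$. Gaussian integration by parts and Lemma~\ref{l:llt} give
\begin{align*}
\E^j[\Psi(U)M_j]&=\lambda^2\sigma_j\,\E^j[g_j^2\Psi'(X_j)]+O(\lambda^2\mu\tau_j^{-1/4})\\
&=\lambda^2\sigma_j\,\E^jf(v(z))+O(\lambda^2\mu\tau_j^{-1/4})\;.
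\end{align*}
After multiplication by $\lambda^2$, these errors add up to $O(\lambda^4\mu)\simeq0$.

Finally, $\lambda^4\sigma_j(\E^jf(v)-f(v))=\tO_{\tau_j}(\lambda^4\tau_j^{-1/2})$. By \eqref{e:negl}, its convolution with $P$ is $O(\lambda^2)$, and there are only $O(|\log\lambda|)$ scales. Combining all this with \eqref{e:Slin} and \eqref{e:AU}, we obtain $S\simeq\lambda^4f(v^t)\sum_{j\le j_t}\sigma_j$. By \eqref{e:c22}, the sum equals $c^{(2,2)}+O(\mu^2)$, which completes the proof.
\end{proof}

\subsection{Removing the local solution}

The fields $U$ and $v^t$ differ by $O(\lambda^4)$, but $f$ may oscillate on even smaller scales. We use the fact that they cross these oscillations transversally as $x$ varies.

\begin{lemma}\label{l:rough}
One has $\lambda^4f(v^t)\simeq\lambda^4f(U)$.
\end{lemma}

\begin{proof}
Fix $t\ge3$ and regard $U$, $v=v^t$ and $q=\partial_xv$ as functions of $x$ at time $t$. Let
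\[
\psi(q)=\frac{q}{q^2+\lambda^4}\;,\qquad\chi(q)=\frac{\lambda^4}{q^2+\lambda^4}\;,\qquad\Delta=\int_v^Uf(a)\,da\;.
\]
Then $q\psi(q)+\chi(q)=1$, $|\psi|\le\lambda^{-2}$ and $|\psi'|\le\lambda^{-4}$. Also $\Delta=O(\lambda^4)$ and
\[
\partial_x\Delta=(f(U)-f(v))\,q+f(U)\,\partial_x(U-v)\;.
\]
It follows that
\[
f(U)-f(v)=\partial_x\bigl(\psi(q)\Delta\bigr)-\psi'(q)\,\partial_xq\;\Delta-\psi(q)f(U)\,\partial_x(U-v)+X\;,
\]
where $X=\chi(q)(f(U)-f(v))$. In the first term we move the derivative onto the heat kernel. The convolution of this term with $\lambda^4P$ is then $O(\lambda^4\lambda^2\sT^{1/2})=O(\lambda^4)$. By Lemma~\ref{l:grad} and \eqref{e:Uv}, the second term is $O(\mu)$ and the third is $O(\lambda^2)$. Both are negligible after multiplication by $\lambda^4$.

Since $|f|\lesssim|G|$, we have $|X|\lesssim|g|\chi(q)+O(\mu)$. Take $h=(\partial_xP_\phi)(z-\cdot)$, restricted to the strip. Its $L^2$ norm is bounded below, and $D_hq=\lambda g\|h\|_{L^2}^2+O(\lambda\mu)$ by \eqref{e:Dfrozen}. A primitive of $\chi$ is $\lambda^2\arctan(\lambda^{-2}q)$, so \eqref{e:malliavin} gives
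\[
\lambda g\|h\|_{L^2}^2\,\E_s\chi(q)=\E_s\bigl[\lambda^2\arctan(\lambda^{-2}q)\,W(h)\bigr]+O(\lambda\mu)=O(\lambda\mu)\;.
\]
Thus $\E_sX=O(\mu)$. Since $X$ is bounded, $\lambda^4X=O(\lambda^4\mu)+\tO_2(\lambda^4)\simeq0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:est}(c)]
By Lemmas~\ref{l:mean}, \ref{l:S} and~\ref{l:rough}, and by \eqref{e:B},
\[
\CL U\simeq N+\lambda^4\bigl[B+c^{(1)}G'^3G+c^{(2)}f\bigr](U)\simeq N+\lambda^4H(U)\;.
\]
The times in $[0,3]$ contribute $O(\lambda)$ to Duhamel's formula, so
\[
U=P_tU_0+\lambda^4P*_0H(U)+P*_3N+O(\lambda)\;.
\]
By \eqref{e:mkappa}, $P*_3N$ differs from the stochastic integral in (c) by a term whose squared norm is at most of order
\[
\lambda^2\int_0^t(1+r)^{-1/2}(1+t-r)^{-1/2}\,dr\lesssim\lambda^2\;.
\]
This proves (c), and with it Theorem~\ref{t:main}.
\end{proof}

\begin{thebibliography}{GHS26}

\bibitem[CS17]{CS} A.~Chandra and H.~Shen. Moment bounds for SPDEs with non-Gaussian fields and application to the Wong--Zakai problem. \emph{Electron. J. Probab.} \textbf{22} (2017).

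\bibitem[DG26]{DG} K.~Dareiotis and M.~Gerencs\'er. It\^o perspective on variance renormalisation. arXiv:2603.22272 (2026).

\bibitem[DR14]{DR} A.~Debussche and M.~Romito. Existence of densities for the 3D Navier--Stokes equations driven by Gaussian noise. \emph{Probab. Theory Related Fields} \textbf{158} (2014), 575--596.

\bibitem[EW26]{EW} S.~Esquivel and H.~Weber. A stochastic flow for the stochastic Allen--Cahn equation with multiplicative noise. arXiv:2608.23540 (2026).

\bibitem[FP10]{FP} N.~Fournier and J.~Printems. Absolute continuity for some one-dimensional processes. \emph{Bernoulli} \textbf{16} (2010), 343--360.

\bibitem[GHS26]{GHS} M.~Gerencs\'er, Y.-S.~Hsu and R.~Steele. The sharp rate of probabilistically strong convergence to the KPZ equation. arXiv:2609.02755 (2026).

\bibitem[GT19]{GT} Y.~Gu and L.-C.~Tsai. Another look into the Wong--Zakai theorem for stochastic heat equation. \emph{Ann. Appl. Probab.} \textbf{29} (2019), 3037--3061.

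\bibitem[Hai14]{Hai} M.~Hairer. A theory of regularity structures. \emph{Invent. Math.} \textbf{198} (2014), 269--504.

\bibitem[HL18]{HL} M.~Hairer and C.~Labb\'e. Multiplicative stochastic heat equations on the whole space. \emph{J. Eur. Math. Soc.} \textbf{20} (2018), 1005--1054.

\bibitem[HP15]{HP} M.~Hairer and \'E.~Pardoux. A Wong--Zakai theorem for stochastic PDEs. \emph{J. Math. Soc. Japan} \textbf{67} (2015), 1551--1604.

\bibitem[IW89]{IW} N.~Ikeda and S.~Watanabe. \emph{Stochastic Differential Equations and Diffusion Processes}, 2nd ed. North-Holland, 1989.

\bibitem[L\^e20]{Le} K.~L\^e. A stochastic sewing lemma and applications. \emph{Electron. J. Probab.} \textbf{25} (2020).

\bibitem[Nua06]{Nualart} D.~Nualart. \emph{The Malliavin Calculus and Related Topics}, 2nd ed. Springer, 2006.

\bibitem[Wal86]{Walsh} J.~B.~Walsh. An introduction to stochastic partial differential equations. Lecture Notes in Math. \textbf{1180}, 265--439. Springer, 1986.

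\bibitem[WZ65]{WZ} E.~Wong and M.~Zakai. On the convergence of ordinary integrals to stochastic integrals. \emph{Ann. Math. Statist.} \textbf{36} (1965), 1560--1564.

\end{thebibliography}

\end{document}
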